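\documentclass[reqno,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\sph}[1]{\mathbb{S}^{#1}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\begin{document}

\title{On the number of perpendicular trajectories in convex billiards}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every convex body in $\R^n$, $n\geq2$, with $C^1$ boundary carries infinitely many geometrically distinct billiard trajectories that leave the boundary orthogonally and return to it orthogonally. Their number grows at least linearly with the number of reflections. Every number between the minimal width and the diameter of the body is a limit of their mean free paths. No symmetry, curvature or non-degeneracy assumption is needed.
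\end{abstract}
\maketitle

\section{Introduction}

Let $K\subset\R^n$, $n\geq2$, be a compact convex set with non-empty interior, whose boundary $S$ is of class $C^1$. A \emph{perpendicular trajectory with $k$ links} is a sequence $(x_0,\dots,x_k)$ of points of $S$ with the following properties:
\begin{itemize}
\item each link $[x_{i-1},x_i]$ has positive length and lies in the interior of $K$, apart from its ends;
\item the law of reflection holds at $x_1,\dots,x_{k-1}$;
\item the first link is orthogonal to $S$ at $x_0$, and the last one at $x_k$.
\end{itemize}
A billiard ball runs back and forth along such a path, so it describes a periodic motion. The trajectory is \emph{prime} if it meets $S$ orthogonally at no intermediate vertex. Prime trajectories are counted up to reversal. Every perpendicular trajectory is obtained by running back and forth along a unique prime one, whose number of links divides $k$. The two have the same \emph{mean free path}, defined as the length divided by the number of links.

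The perpendicular trajectories with one link are the double normals of $K$. By a theorem of Lusternik and Schnirelmann there are at least $n$ of them; see Kuiper \cite{Kui} for general convex bodies and Bos \cite{Bos} for Riemannian balls. An ellipsoid with distinct axes has exactly $n$.

Perpendicular trajectories are the billiard counterpart of brake orbits, which are the motions in a potential well that come to rest twice (cf.\ \cite{Iri}). Seifert \cite{Sei} conjectured that a well homeomorphic to an $n$-ball contains at least $n$ brake orbits; on this problem see \cite{LZ,GGP,GL}. One cannot ask for more, since a non-resonant harmonic oscillator has exactly $n$. We consider the corresponding question for billiards: can a convex table have only $n$, or only finitely many, prime perpendicular trajectories?

In the plane the question can be approached through twist maps. In higher dimensions we know of no general lower bound beyond the $n$ double normals. The estimates of Farber--Tabachnikov \cite{FT}, Karasev \cite{Kar} and Mazzucchelli \cite{Maz} produce many periodic trajectories, but not perpendicular ones. Lu \cite{Lu} found infinitely many even periodic orbits for a class of reversible Lagrangian systems on closed manifolds, a setting that does not include billiards. We answer the question negatively in every dimension.

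Let $D$ be the diameter of $K$ and let $W$ be its minimal width.

\begin{thm}\label{thm:main}
Let $k$ be a power of $2$. For every $a\in[kW,kD]$, there is a perpendicular trajectory with $k$ links whose length belongs to $[a-7D,a]$.
\end{thm}

Let $N(k)$, possibly infinite, be the number of prime perpendicular trajectories with at most $k$ links.

\begin{cor}\label{cor:main}
The body $K$ carries infinitely many prime perpendicular trajectories. The closure of the set of their mean free paths contains $[W,D]$. Moreover, $N(1)=\infty$ if $W=D$, and in all cases
\[
N(k)\geq \frac{D-W}{16D}\,k\qquad\text{for every }k\geq1.
\]
\end{cor}

\begin{proof}
The statement on mean free paths follows from Theorem~\ref{thm:main} on dividing by $k$. If $k$ is a power of $2$, apply the theorem to those numbers $a=kD-8iD$, $i=0,1,\dots$, that are at least $kW$. The intervals are disjoint, so we get more than $k(D-W)/(8D)$ distinct mean free paths. They come from distinct prime trajectories with at most $k$ links. For general $k$, use a power of $2$ in $(k/2,k]$.

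Suppose that $W=D$. Given a unit vector $\nu$, take points of $K$ where $\langle\cdot,\nu\rangle$ is minimal and maximal. The chord between them has length at most $D$, and its component along $\nu$ is at least $W$. It is therefore a double normal parallel to $\nu$. Hence $N(1)=\infty$.
\end{proof}

The prime trajectories found in this way have a power of $2$ as their number of links. Our second result concerns odd numbers of links.

\begin{thm}\label{thm:prime}
Suppose that $K$ has finitely many double normals. For every sufficiently large prime number $p$, there are at least $n-1$ prime perpendicular trajectories with exactly $p$ links and with length at least $pD-7(n-1)D$.
\end{thm}

The finiteness assumption cannot be dropped, because every prime perpendicular trajectory of a round ball has a single link. We do not claim that the linear rate in Corollary~\ref{cor:main} is optimal, and our results do not decide Seifert's conjecture for smooth potentials.

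Perpendicular trajectories with $k$ links are the critical points of the length on a space $G_k$ of inscribed polygonal lines. This space has the homotopy type of $\sph{n-1}$ for every $k$, so its topology alone does not separate new trajectories from iterated double normals. We study instead the homology of $G_k$ relative to the superlevel sets of the length. For $k=1$ it is non-zero at all levels between $W$ and $D$. Smith theory, applied to the reversal of polygonal lines, doubles this range each time $k$ is doubled. On the other hand, a sliding homotopy kills every relative class as soon as the level is lowered by $7D$, whatever $k$ is. Critical values must therefore occur throughout the range.

The idea of playing a Smith inequality against a uniform bound on the lifetime of homology classes comes from Shelukhin's work on the Hofer--Zehnder conjecture \cite{She}. It was applied to Reeb flows by \c{C}ineli--Ginzburg--G\"urel \cite{CGG}, and Smith theory for doubled chords is used for brake orbits by Gao--Li \cite{GL}. The sliding homotopy is a relative of those of Bangert \cite{Ban} and Bangert--Klingenberg \cite{BK}; see \cite{Maz} for such techniques in billiards.

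\subsection*{Organization of the paper}
Section~\ref{se:top} states the three topological facts that we need. Section~\ref{se:bil} sets up the variational problem, constructs the sliding homotopy and proves the two theorems.

\section{Critical point theory with an involution}\label{se:top}

Homology is singular homology with coefficients in $\Z/2\Z$. In this section, $X$ is a finite-dimensional smooth manifold without boundary, and $f:X\to\R$ is a $C^1$ function whose superlevel sets $\{f\geq a\}$ are all compact.

\subsection{Lusternik--Schnirelmann theory}

\begin{lem}\label{lem:def}
If $f$ has no critical value in $[b,a]$, then $H_*(\{f>b\},\{f>a\})=0$.
\end{lem}

\begin{proof}
Choose a smooth compactly supported vector field $Z$ with $df(Z)\geq0$ everywhere and $df(Z)>0$ on the compact set $f^{-1}([b,a])$. Its forward flow preserves both sets, and sends $\{f>b\}$ into $\{f>a\}$ in finite time.
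\end{proof}

\begin{thm}[{Lusternik--Schnirelmann; see \cite{Szu}}]\label{thm:LS}
Suppose that $f$ is invariant under a smooth free involution of $X$. Assume that there is a continuous map $\sph m\to\{f\geq a\}$ intertwining the antipodal map with this involution. If $\{f\geq a\}$ contains finitely many critical points, then $f$ has at least $m+1$ distinct critical values in $[a,\infty)$.
\end{thm}

We recall where these values come from. For $1\leq i\leq m+1$, let $c_i$ be the supremum of $\min_A f$ over the compact invariant sets $A$ of Krasnosel'ski\u{\i} genus at least $i$. The Borsuk--Ulam theorem gives $c_i\geq a$. Each $c_i$ is a critical value. If two of them coincide, the critical set at that level has genus at least $2$, so it is infinite.

\subsection{Smith theory}

\begin{thm}[Smith]\label{thm:smith}
Let $\rho$ be a smooth involution of $X$, and let $U\subset X$ be open and invariant. Denote the fixed sets by $X^\rho$ and $U^\rho$. If $H_*(X,U)=0$, then $H_*(X^\rho,U^\rho)=0$.
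\end{thm}

Indeed, the manifolds $X$ and $U$ have equivariant triangulations \cite{Ill}. The mapping cone of $U\hookrightarrow X$ is thus equivariantly homotopy equivalent to a finite-dimensional $\Z/2\Z$-CW complex, which is acyclic mod $2$ by assumption. The fixed set of such a complex is again acyclic mod $2$ \cite[Theorem~VII.10.5]{Bro}. The fixed set of the cone is the mapping cone of $U^\rho\hookrightarrow X^\rho$.

\section{Lower bounds on perpendicular trajectories}\label{se:bil}

\subsection{A variational principle for perpendicular trajectories}

We begin with an elementary observation.
\begin{itemize}
\item[$(*)$] A chord of $K$ that is transverse to $S$ at one end lies in the interior of $K$, apart from its ends, and is transverse to $S$ at the other end.
\end{itemize}
If an inner point of the chord belonged to $S$, a supporting hyperplane at that point would contain the whole chord. As $S$ is $C^1$, this hyperplane would be tangent to $S$ at both ends, contrary to the assumption. So the chord passes through the interior of $K$, and it cannot lie in the tangent hyperplane at either end.

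A chord of length $D$ is a double normal. By $(*)$ its midpoint is interior to $K$, and we take this point as the origin. Put $m=n-1$. Radial projection is a $C^1$ diffeomorphism $h:\sph m\to S$, and there is a point $e\in\sph m$ with
\[
|h(e)-h(-e)|=D.
\]
We give $S$ the smooth structure transported by $h$.

Define
\[
G_k=\{(x_0,\dots,x_k)\in S^{k+1}\mid x_{i-1}\neq x_i\text{ for }1\leq i\leq k\}.
\]
On this manifold we have the $C^1$ functions
\[
\ell_i=|x_i-x_{i-1}|,\qquad L=\sum_{i=1}^k\ell_i,\qquad B=\sum_{i=1}^k\log\ell_i.
\]
Both $L$ and $B$ are invariant under the reversal $\rho(x_0,\dots,x_k)=(x_k,\dots,x_0)$. We write
\[
G_k^a=\{x\in G_k\mid L(x)>a\}.
\]
As in \cite{FT}, the product of the lengths of the links will control the non-compactness of $G_k$.

\begin{lem}\label{lem:crit}
The critical points of $L$ on $G_k$ are the perpendicular trajectories with $k$ links. Moreover, there are $\delta_0>0$ and a compact set $Q\subset G_k$ that contains the critical points of $L+\delta B$ for all $\delta\in[0,\delta_0]$.
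\end{lem}

\begin{proof}
Put $u_i=(x_i-x_{i-1})/\ell_i$ and $\omega_i=1+\delta/\ell_i\geq1$. Let $\pi_x$ be the orthogonal projection onto $T_xS$. The critical points of $L+\delta B$ are the solutions of
\begin{equation}\label{eq:crit}
\pi_{x_0}u_1=0,\qquad
\omega_i\,\pi_{x_i}u_i=\omega_{i+1}\,\pi_{x_i}u_{i+1}\quad(0<i<k),\qquad
\pi_{x_k}u_k=0.
\end{equation}

Consider a sequence of solutions $x^\nu$ with parameters $\delta^\nu\geq0$ tending to $0$. After passing to a subsequence, $x_i^\nu\to x_i\in S$ and $u_i^\nu\to u_i$ for every $i$. We show by induction on $i$ that
\begin{equation}\label{eq:ind}
|\pi_{x_{i-1}}u_i|<1\qquad\text{and}\qquad x_{i-1}\neq x_i.
\end{equation}
The first property implies the second. Indeed, when two points of a $C^1$ hypersurface tend to the same point, the limiting direction of their secant is tangent. For $i=1$, the first property follows from $\pi_{x_0}u_1=0$. Suppose that \eqref{eq:ind} holds for some $i<k$. Then $\omega_i^\nu\to1$, and $|\pi_{x_i}u_i|<1$ by $(*)$. Since $\omega_{i+1}^\nu\geq1$, equation \eqref{eq:crit} gives
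\[
|\pi_{x_i}u_{i+1}|\leq|\pi_{x_i}u_i|<1.
\]
This completes the induction. Every such sequence therefore has a limit point in $G_k$, which proves the existence of $\delta_0$ and $Q$.

Apply the same argument to a constant sequence with $\delta^\nu=0$. It shows that the links of a critical point of $L$ cross the interior of $K$ and are transverse to $S$. At an intermediate vertex $x_i$, the vector $u_i$ points outwards and $u_{i+1}$ points inwards. The equality of their tangential components is then the law of reflection. The first and last equations in \eqref{eq:crit} express orthogonality. Conversely, a perpendicular trajectory solves \eqref{eq:crit} with $\delta=0$.
\end{proof}

\begin{lem}\label{lem:proper}
For every compact set $A\subset G_k$, there is a $\rho$-invariant $C^1$ function $f\leq L$ on $G_k$ such that:
\begin{itemize}
\item the sets $\{f\geq a\}$ are compact;
\item $f$ and $L$ have the same critical points;
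\item $f=L$ on $A$ and at these critical points.
\end{itemize}
Consequently, if $L$ has no critical value in $[b,a]$, then $H_*(G_k^b,G_k^a)=0$.
\end{lem}

\begin{proof}
Choose $R$ with $B>-R$ on $A\cup Q$. Let $\chi:\R\to\R$ be smooth, with $\chi=0$ on $[-R,\infty)$, $0\leq\chi'\leq\delta_0$ and $\chi(t)\to-\infty$ as $t\to-\infty$. Set $f=L+\chi(B)$. The function $L$ is bounded, and $B\to-\infty$ when one leaves the compact subsets of $G_k$. So the superlevel sets of $f$ are compact. Since $df=dL+\chi'(B)\,dB$, Lemma~\ref{lem:crit} places the critical points of $f$ in $Q$, and $f=L$ near $Q$.

For the last assertion, take a relative cycle of $(G_k^b,G_k^a)$ and let $A$ be its support. It is a relative cycle of the smaller pair $(\{f>b\},\{f>a\})$. There it is a relative boundary, by Lemma~\ref{lem:def}.
\end{proof}

\subsection{The sliding homotopy}

\begin{prop}\label{prop:slide}
For every $k\geq1$, there is a homotopy $r_t:G_k\to G_k$, $t\in[0,1]$, starting at the identity, such that:
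\begin{enumerate}
\item[(i)] $L(r_t(x))\geq L(x)-7D$ for all $x$ and $t$;
\item[(ii)] $r_1(x)=\sigma(x_k)$, where $\sigma:S\to G_k$ is continuous and $L\circ\sigma\geq kD-4D$.
\end{enumerate}
\end{prop}

\begin{proof}
We describe polygonal lines by the coordinates
\[
y_i=(-1)^ih^{-1}(x_i)\in\sph m.
\]
The condition $x_{i-1}\neq x_i$ says that $y_{i-1}$ and $y_i$ are not antipodal. The length
\[
\ell_i=\big|h((-1)^iy_i)-h((-1)^{i-1}y_{i-1})\big|
\]
depends only on the pair $(y_{i-1},y_i)$ and on the parity of $i$. It is at most $D$, and it equals $D$ when $y_{i-1}=y_i\in\{e,-e\}$.

\smallskip
\emph{Step 1: prolonging the line.} For a unit vector $v\perp e$, consider the meridian
\[
\mu_v(\theta)=-\cos(\pi\theta/2)\,e+\sin(\pi\theta/2)\,v,\qquad 0\leq\theta\leq2.
\]
Extend it by $-e$ for $\theta\leq0$ and by $e$ for $\theta\geq2$. Let $g$ be the affine function with $g(0)=-(k+1)$ and $g(2)=1$. Given $(y_0,\dots,y_k)\in G_k$, write $y_k=\mu_v(\theta)$ with $\theta\in[0,2]$, and set
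\[
y_{k+j}=\mu_v(g(\theta)+j),\qquad 1\leq j\leq k+1.
\]
All these points equal $-e$ if $\theta=0$, and all equal $e$ if $\theta=2$. They are therefore well-defined continuous functions of $y_k$.

For $j\geq1$, the spherical distance between $y_{k+j}$ and $y_{k+j+1}$ is at most $\pi/2$. The points $y_k$ and $y_{k+1}$ lie on one meridian, and they coincide when $y_k$ is a pole. So no two consecutive points are antipodal, and $(y_0,\dots,y_{2k+1})\in G_{2k+1}$.

For $j\geq1$, the link from $y_{k+j}$ to $y_{k+j+1}$ has length $D$ unless $-1<g(\theta)+j<2$. This leaves at most three values of $j$. Counting also the link from $y_k$ to $y_{k+1}$, we see that
\begin{equation}\label{eq:four}
\text{at most four of }\ell_{k+1},\dots,\ell_{2k+1}\text{ differ from }D.
\end{equation}

\smallskip
\emph{Step 2: windows.} Let $J$ be the even element of $\{k,k+1\}$. For even $j$ with $0\leq j\leq J$, let $w_j=(y_j,\dots,y_{j+k})\in G_k$. Since $j$ is even, the links of $w_j$ have lengths $\ell_{j+1},\dots,\ell_{j+k}$. By \eqref{eq:four},
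\begin{equation}\label{eq:window}
L(w_j)=L(x)-\sum_{i=1}^j\ell_i+\sum_{i=k+1}^{k+j}\ell_i\geq L(x)-4D.
\end{equation}
We have $w_0=x$. The last window $w_J$ depends only on $x_k$, and we call it $\sigma(x_k)$. By \eqref{eq:four} again, $L(w_J)\geq kD-4D$.

\smallskip
\emph{Step 3: passing from one window to the next.} Define $\gamma:[0,2k+1]\to\sph m$ by $\gamma(i)=y_i$, joining consecutive points by the minimizing great circle arc at constant speed. This path depends continuously on $x$. Its speed is everywhere less than $\pi$, so $\gamma(t)$ and $\gamma(t')$ are not antipodal when $|t-t'|\leq1$.

Fix an even $j$ with $0\leq j\leq J-2$. For $s\in[0,k+2]$ and $0\leq i\leq k$, put
\[
\tau_i(s)=j+\min\big(\max(s,i),\,i+2\big).
\]
Then $0\leq\tau_i(s)-\tau_{i-1}(s)\leq1$, so
\[
w_{j,s}=\big(\gamma(\tau_0(s)),\dots,\gamma(\tau_k(s))\big)
\]
belongs to $G_k$. We have $w_{j,0}=w_j$ and $w_{j,k+2}=w_{j+2}$.

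Consider the $i$-th link of $w_j$, where $3\leq i\leq k$. If $s\leq i-1$, it is also the $i$-th link of $w_{j,s}$. If $s\geq i$, it is the $(i-2)$-th link of $w_{j,s}$. In both cases its position has the same parity, so its length is unchanged. At most one $i$ satisfies $i-1<s<i$. Thus all links of $w_j$ but at most three appear in $w_{j,s}$, at distinct positions. With \eqref{eq:window}, this gives
\[
L(w_{j,s})\geq L(w_j)-3D\geq L(x)-7D.
\]
Concatenating these homotopies for $j=0,2,\dots,J-2$ yields $(r_t)$.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{lem}\label{lem:nonzero}
If $k$ is a power of $2$ and $a\geq kW$, then $H_*(G_k,G_k^a)\neq0$.
\end{lem}

\begin{proof}
Start with $k=1$ and the direction map
\[
u:G_1\to\sph m,\qquad u(x_0,x_1)=\frac{x_1-x_0}{|x_1-x_0|}.
\]
It has the section $y\mapsto(h(-y),h(y))$, so it is onto in homology. Let $\nu$ be a unit vector along which the width of $K$ equals $W$. A chord with direction $\nu$ has length at most $W\leq a$, so $u(G_1^a)$ misses $\nu$. As $m\geq1$, the restriction of $u$ to $G_1^a$ is zero on $H_m$. Hence $H_m(G_1^a)\to H_m(G_1)$ is not onto, and $H_m(G_1,G_1^a)\neq0$.

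The fixed set of $\rho$ in $G_{2k}$ consists of the lines $(x_0,\dots,x_{k-1},x_k,x_{k-1},\dots,x_0)$. It is a copy of $G_k$ on which the length is doubled. The fixed pair of $(G_{2k},G_{2k}^{2a})$ is therefore $(G_k,G_k^a)$. The lemma follows from Theorem~\ref{thm:smith} by induction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $b=a-7D$ and consider the inclusion
\[
\iota:(G_k,G_k^a)\to(G_k,G_k^b).
\]
By Proposition~\ref{prop:slide}(i), $(r_t)$ is a homotopy of maps of pairs from $\iota$ to $r_1$. Since $kD-4D>b$, part (ii) shows that $r_1$ takes all its values in $G_k^b$. Thus $\iota_*=0$.

Suppose that $L$ has no critical value in $[b,a]$. Then $H_*(G_k^b,G_k^a)=0$ by Lemma~\ref{lem:proper}, and the exact sequence of the triple shows that $\iota_*$ is an isomorphism. Hence $H_*(G_k,G_k^a)=0$, contradicting Lemma~\ref{lem:nonzero}. So $L$ has a critical point with value in $[b,a]$. By Lemma~\ref{lem:crit}, it is a perpendicular trajectory.
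\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:prime}]
Let $p$ be an odd prime. The reversal $\rho$ acts freely on $G_p$, since the two middle vertices of a line are distinct. We construct, for $0\leq j\leq m$, equivariant maps
\[
\varphi_j:\sph j\to\{L\geq pD-7jD\}\subset G_p.
\]
For $\varphi_0$, take the line that runs $p$ times along a chord of length $D$, together with its reverse.

Suppose that $\varphi_j$ is given and that $j<m$. The homotopy $r_t\circ\varphi_j$ stays in $\{L\geq pD-7(j+1)D\}$. It ends at $\sigma\circ\psi$ for some map $\psi:\sph j\to S$. As $j<m$, the map $\psi$ is null-homotopic, and $\sigma(S)$ lies in $\{L\geq pD-4D\}$. So $\varphi_j$ extends to the upper hemisphere of $\sph{j+1}$, with values in $\{L\geq pD-7(j+1)D\}$. Extending it to the lower hemisphere by equivariance gives $\varphi_{j+1}$.

Put $a=pD-7mD$. Since $p$ is prime, a perpendicular trajectory with $p$ links is either prime or an iterated double normal. There are finitely many of the latter. For $p$ large, every double normal of length $\lambda<D$ satisfies $p\lambda<a$. Every non-prime critical point in $\{L\geq a\}$ then has length $pD$.

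If $\{L\geq a\}$ contains infinitely many critical points, infinitely many of them are prime and we are done. Otherwise, let $f$ be the function given by Lemma~\ref{lem:proper} for $A=\varphi_m(\sph m)$. By Theorem~\ref{thm:LS}, $f$ has at least $m+1=n$ distinct critical values in $[a,\infty)$, and so does $L$. At least $n-1$ of these values differ from $pD$. They are the lengths of $n-1$ distinct prime perpendicular trajectories with $p$ links.
\end{proof}

\end{document}
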